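\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{tikz}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{rmk}[defn]{Remark}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\CY}{\mathrm{CY}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sph}{\operatorname{Sph}}
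\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[Mirrors of del Pezzo surfaces as stability conditions]{The mirror family of a del Pezzo surface as a space of stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for every del Pezzo surface $S$, the whole moduli space of mirror curves injects into the space of stability conditions of the canonical bundle of $S$ modulo monodromy, with central charges given by periods. We also prove that, for generic parameters, stable objects of non-zero rank or degree decay along finite attractor flow trees into spherical objects.
\end{abstract}

\maketitle

\section{Introduction}

The stability conditions on a triangulated category $\D$ form a complex manifold $\Stab(\D)$, on which the central charge $Z\colon K(\D)\to\C$ is a local coordinate \cite{B}. When $\D$ is $\CY_3$, mirror symmetry predicts that the entire moduli space of the mirror lies inside $\Stab(\D)$ modulo autoequivalences, with central charges given by periods \cite{Dou,Br2}. Sutherland \cite{Su} proved this for the $A_2$ quiver, whose mirror curves are the fibres of a rational elliptic surface with a fibre of type $II^*$ at infinity. Bridgeland and Smith \cite{BSm} extended his result to quivers from triangulated surfaces, where flat geometry describes the stable objects. There is no such description for sheaves on the canonical bundle of a del Pezzo surface. Here Bayer and Macr\`i \cite{BM} proved the prediction for $\Pb^2$, using the classification of stable bundles and estimates on hypergeometric functions.

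In this paper we prove the prediction for every complex del Pezzo surface $S$. Let $\D$ be the bounded derived category of coherent sheaves on the total space of $\omega_S$ which are supported on the zero section. If $S$ has degree $d$, its mirrors are rational elliptic surfaces $w\colon Y_m\to\Pb^1$ with a fibre $D$ of type $I_d$ at infinity. The parameter $m$ runs over a torus $\Tb\cong(\C^*)^{9-d}$, and the moduli space of mirror curves is
\[
M=\{(m,u)\in\Tb\times\C \mid w^{-1}(u)\subset Y_m \text{ is smooth}\}.
\]
Up to a finite cover this is the stringy K\"ahler moduli space of $\omega_S$. Its fibres $M_m$ are the $u$-planes of the five-dimensional Seiberg--Witten theories of rank one \cite{CM}. The lattice $H_2(Y_m\setminus D,w^{-1}(u))$ is identified with $K(\D)$, and we take periods of the $2$-form $\Omega$ on $Y_m$ with simple poles along $D$.

In sections two to six we lift the periods to a connected component $\Stab^0(\D)$. As in \cite{Su}, $\Aut^0(\D)$ denotes the group of transformations of this component which are induced by autoequivalences.

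\begin{thm}\label{main}
There is a holomorphic map
\begin{center}
\begin{tikzpicture}[auto]
 \node (A) at (0,0) {$\widetilde{M}$};
 \node (B) at (3.2,0) {$\Stab^0(\D)$};
 \node (C) at (3.2,-1.5) {$\Hom(K(\D),\C)$};
 \draw[->] (A) to node {$f$} (B);
 \draw[->] (A) to node [swap] {$\int\Omega$} (C);
 \draw[->] (B) to node {$Z$} (C);
\end{tikzpicture}
\end{center}
on the universal cover of $M$, equivariant for a homomorphism $\rho\colon\pi_1(M)\to\Aut^0(\D)$. Small loops around the discriminant act by spherical twists. On a branch near $u=\infty$ all skyscraper sheaves are stable, and the loops in that region act by tensoring with line bundles.
\end{thm}

The proof needs no formula for the periods. We first treat those $m$ for which the periods of closed cycles are real. The $u$-plane then has a preferred origin, which singles out an exceptional collection on $S$. We then vary $m$, and control the stable objects by the attractor flow. This flow moves $u$ so as to decrease the mass of an object as fast as possible, and branches whenever the object decays. It yields the following description of stable objects.

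\begin{thm}\label{flow}
Suppose that the singular fibres of $Y_m$ other than $D$ are of type $I_1$. Let $E$ be stable at a point of $\widetilde M$ over $m$, with non-zero rank or non-zero degree, and with phase outside a countable set depending only on $m$. Then the attractor flow tree of $E$ is finite. Each of its leaves ends at a singular fibre, and carries the spherical object which becomes massless there. Only finitely many trees occur for a given starting point and class.
\end{thm}

In section seven we study the autoequivalences in the image of $\rho$, and deduce that the stability condition determines the point of $M$.

\begin{thm}\label{inj}
The map $f$ induces an injective immersion $\widetilde M/\ker\rho\to\Stab^0(\D)$. In particular $M$ injects into $\Stab^0(\D)/\rho(\pi_1(M))$.
\end{thm}

\begin{rmk}
Flow trees are due to Denef \cite{Den}. Kontsevich and Soibelman \cite{KS} studied them for complex integrable systems, and conjectured embeddings like that of Theorem \ref{inj}. Theorem \ref{flow} is the existence and finiteness statement of the split attractor flow conjecture, at the level of objects. That conjecture was proved for $\Pb^2$ in \cite{BDLP} and studied for $\Pb^1\times\Pb^1$ in \cite{LPR}. We do not discuss the accompanying wall-crossing identities for Donaldson--Thomas invariants. Nor do we determine $\ker\rho$, or the whole of $\Stab^0(\D)$, in which the image of $f$ has codimension two.
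\end{rmk}

\section{Periods}

In this section we define the mirror family and describe its periods near the singular fibres. We then show that for real $m$ the imaginary parts of the periods give the $u$-plane the structure of a cone.

Write $\Gamma=K(\D)=K(S)$, a lattice of rank $n=12-d$. Let $\delta$ be the class of a skyscraper sheaf $\cO_y$, and put $H=-K_S$ and $\deg=H\cdot c_1$. If $\chi$ is the Euler form of $S$, then the Euler form of $\D$ is
\[
\langle\gamma,\gamma'\rangle=\chi(\gamma,\gamma')-\chi(\gamma',\gamma)=\rk\gamma\,\deg\gamma'-\rk\gamma'\,\deg\gamma .
\]
Let $\Gamma_0$ be its kernel, and let $N=(\Gamma/\Gamma_0)\otimes\R$, a plane with coordinates $(\rk,\deg)$. The twist $\Phi_V$ in a spherical object of class $v$ acts on $\Gamma$ by $\Phi_v(\gamma)=\gamma-\langle v,\gamma\rangle v$.

A \emph{distinguished basis} of a Lefschetz fibration over $\C$ consists of the thimbles of a system of disjoint paths in a large disc, joining a boundary point $u$ to the critical values. The paths are numbered anticlockwise at $u$.

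\begin{thm}[{\cite{AKO1}, and \cite{AKO2} for $\Pb^1\times\Pb^1$}]\label{ako}
There is a rational elliptic surface $w\colon Y\to\Pb^1$, with a fibre $D=w^{-1}(\infty)$ of type $I_d$ and $n$ further fibres of type $I_1$, together with an isomorphism $H_2(Y\setminus D,w^{-1}(u))\cong\Gamma$. It takes the intersection form of boundary cycles to $\langle-,-\rangle$, and a distinguished basis to the classes of a full exceptional collection on $S$.
\end{thm}

Hurwitz moves act by mutations, so every distinguished basis comes from a full exceptional collection.

Let $D^\perp\subset\Pic Y$ be the orthogonal complement of the components of $D$, and put $\Lambda=D^\perp/\Z[D]$ and $\Tb=\Hom(\Lambda,\C^*)$. By \cite[Sect 5]{GHK} the pair $(Y,D)$ belongs to a family of marked pairs $(Y_m,D)$ over $\Tb$, for which the restriction map $D^\perp\to\Pic^0(D)=\C^*$ is $m$. As $\cO(D)|_D$ is trivial, $|D|$ is an elliptic pencil, and we choose $w\colon Y_m\to\Pb^1$ depending algebraically on $m$. The discriminant $\Delta(m,u)$ has degree $n$ in $u$, and $M=\{\Delta\ne0\}$. Let $\Tb^\circ\subset\Tb$ be the non-empty Zariski open set over which the roots of $\Delta$ are simple. Let $M_\infty=\{|u|>R(m)\}$, where $R$ is a sufficiently large continuous function.

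We transport the isomorphism of Theorem \ref{ako} over $\widetilde M$, and put $Z(\gamma)=\int_\gamma\Omega$. The derivative $\omega_u=\partial_uZ$ is the period map of a holomorphic differential on the fibre. It is therefore an isomorphism $N\to\C$ of real vector spaces, and
\begin{equation}\label{riemann}
\im\big(\overline{\omega_u(\gamma)}\,\omega_u(\gamma')\big)=A_u\langle\gamma,\gamma'\rangle,\qquad A_u>0 .
\end{equation}
In particular $Z|_{\Gamma_0}$ does not depend on $u$.

Suppose that $m\in\Tb^\circ$, and let $p$ be a critical value with thimble $v$. Then $a=Z(v)$ is a local coordinate centred at $p$, and the Picard--Lefschetz formula gives
\begin{equation}\label{node}
Z(\gamma)=\frac{\langle v,\gamma\rangle}{2\pi i}\,a\log a+h_{m,a}(\gamma),
\end{equation}
where $h$ is holomorphic in $(m,a)$. An anticlockwise loop around $p$ replaces $Z$ by $Z\circ\Phi_v^{-1}$. We write $Z_p=h_{m,0}$. At a fibre of type $I_k$ the non-zero periods of a generator of the relative dualising sheaf are bounded away from zero. At infinity such a generator is $u\omega_u$, so there is a $c>0$ with
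\begin{equation}\label{systole}
|\omega_u(\gamma)|\ge\frac{c}{1+|u|}\qquad\text{for all } u\in M_m,\ \gamma\in\Gamma\setminus\Gamma_0 .
\end{equation}

\begin{lemma}\label{infinity}
We can normalise $\Omega$ by $Z(\delta)=-1$. Then $\Gamma_0/\Z\delta\cong\Lambda$ and $m=\exp(2\pi iZ|_{\Gamma_0})$. The monodromy of any loop in $M_\infty$ is the tensor product with a line bundle. On $\widetilde M_\infty$ we have
\begin{equation}\label{large}
Z(\gamma)=-\int_S\exp\Big(-\frac{i\log u}{2\pi}H\Big)\,\zeta\,\ch\gamma ,
\end{equation}
where $\zeta\in1+H^{>0}(S,\C)$ is holomorphic in $\log m$ and $1/u$, including at $u=\infty$.
\end{lemma}

\begin{proof}
Let $\gamma_1,\dots,\gamma_n$ be a distinguished basis. A large anticlockwise circle replaces $Z$ by $Z\circ\Phi^{-1}$, where $\Phi=\Phi_{\gamma_1}\cdots\Phi_{\gamma_n}$. If $\gamma'=\Phi_{\gamma_{j+1}}\cdots\Phi_{\gamma_n}\gamma$, then semiorthogonality gives
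\[
\chi(\gamma_j,\Phi\gamma)=\chi(\gamma_j,\gamma')-\langle\gamma_j,\gamma'\rangle=\chi(\gamma',\gamma_j)=\chi(\gamma,\gamma_j).
\]
So $\Phi=-\otimes\omega_S$ by Serre duality.

Let $\tau$ be the class of a small torus around a node of $D$. There is an exact sequence $0\to\Z\tau\to H_2(Y_m\setminus D)\to D^\perp\to0$, and $m$ is the exponential of $2\pi i$ times the periods once $\int_\tau\Omega=\pm1$ \cite[Sect 3]{Fr}. Now $\Gamma_0$ is the quotient of $H_2(Y_m\setminus D)$ by the class of a fibre, so $\Gamma_0/\Z\tau\cong\Lambda$ is torsion-free. The boundary of a class of rank zero is invariant under $\Phi$, so it is a multiple of the vanishing cycle of $D$. The variation of such a class is therefore a multiple of $\tau$. It is also its degree times $\delta$, and hence $\delta=\pm\tau$.

A loop in $M_\infty$ can be moved to lie over $\Tb^\circ$. Its monodromy then permutes the distinguished bases, and so preserves $\chi$. It fixes $\delta$, so it preserves $\rk=\chi(-,\delta)$, and hence the degree of classes of rank zero. On $\Pic S=\{\rk=0\}/\Z\delta$ it is thus an isometry fixing $H$. It is trivial on $H^\perp=\Lambda$, so it is trivial on $\Pic S$. It takes $[\cO_S]$ to a class of rank one and self-pairing $1$, that is, to the class of a line bundle $L$. After composing with $-\otimes L^{-1}$ it preserves $\rk$, $c_1$ and $\chi(\cO_S,-)$, and so is the identity.

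Finally, \eqref{large} defines a function $\zeta$ which is single-valued in $u$. It grows at most like a power of $\log|u|$, so it extends over $u=\infty$.
\end{proof}

It follows that $Z$ is an immersion. It is also injective on $\widetilde M_\infty$. Indeed $Z|_{\Gamma_0}$ determines $\log m$, and the period of a class of rank zero and non-zero degree then determines $\log u$.

\begin{defn}
We call $m$ real if $Z(\Gamma_0)\subset\R$, that is, if $m$ lies in the maximal compact subgroup of $\Tb$. In this case we define $e(u)\in N$ by $\im Z_u=\langle e(u),-\rangle$.
\end{defn}

\begin{prop}\label{cone}
Let $m\in\Tb^\circ$ be real. We can cut the $u$-plane from each critical value to infinity so that a branch of $e$ on the cut plane extends to an orientation-reversing homeomorphism $\C\to N$. The cut from a critical value with thimble $v$ runs radially outwards along the line $\R v$.
\end{prop}

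\begin{proof}
By \eqref{riemann}, if $u$ has velocity $\overline{\omega_u(\xi)}$ then $e$ has velocity $A_u\xi$. So $e$ is an orientation-reversing local diffeomorphism. Near a critical value, cut along one half of the line $\im a=0$, and choose $\gamma$ with $\langle v,\gamma\rangle>0$. By \eqref{node}, $\im Z(\gamma)$ is continuous across the cut, and is strictly increasing in $\re a$ for fixed $\im a$. Hence $e$ is a topological chart there too, and it takes the line $\im a=0$ into $\R v$.

The transition maps between these charts are given by elements of $\mathrm{SL}(N)$. So the dilations of $N$ define a continuous flow on $\C$, and Lebesgue measure on $N$ defines a locally finite measure which the flow expands uniformly. There is no closed orbit, since it would bound an invariant disc. The fixed points are the zeros of $e$, and they are sources.

By \eqref{large} the function $\rk e(u)=\frac1{2\pi}\log|u|+O(1)$ is single-valued near infinity, and the flow rescales it. So the flow is complete and its backward orbits are bounded. By the Poincar\'e--Bendixson theorem every backward orbit tends to a source. The basins of the sources are open and disjoint, so there is exactly one source $o$. The chart at $o$ now extends along the flow to the required homeomorphism.
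\end{proof}

We call the non-constant orbits \emph{rays}. Several critical values may lie on one ray, in which case their cuts overlap and their thimbles are orthogonal. We also allow $o$ to be a critical value. Its cut is then either of the two rays along $\R v$.

\section{Hearts}

In this section we collect the facts about $\D$ that we need. We give a criterion for a tilt of a finite length heart to support a stability condition, and we compare such tilts with tilts of the category of sheaves.

All stability conditions $\sigma=(Z,\cP)$ satisfy the support property $\|E\|\le C|Z(E)|$ for semistable $E$, where $\|-\|$ is a fixed norm on $\Gamma\otimes\R$. We call $C$ a \emph{support constant}. The \emph{mass} of an object is the sum of $|Z|$ over its stable factors. Stability of a given object is an open condition, and semistability is a closed one. A lift of a connected family of central charges is determined by its value at one point. Consequently an element of $\Aut^0(\D)$ is determined by its action on $\Gamma$ and on one point.

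Suppose that $|Z'(E)-Z(E)|\le\frac1{10}|Z(E)|$ for all semistable $E$. By \cite[Thm 7.1]{B} the segment from $Z$ to $Z'$ lifts to a path from $\sigma$ to some $\sigma'$, and phases move by less than $\frac1{20}$. We call $\sigma'$ a \emph{small deformation} of $\sigma$. If an object is semistable for one of the two, then its two masses differ by a factor of at most $2$. So the support constant at most doubles, and a path of central charges can be lifted for as long as the support constant stays bounded.

\begin{lemma}\label{small}
Let $\sigma'$ be a small deformation of $\sigma$.
\begin{enumerate}
\item If $\im Z'=\im Z$, then $\cP'(0)=\cP(0)$ and $\cP'(0,1)=\cP(0,1)$.
\item Let $V$ be spherical. If all $\sigma$-stable objects of mass less than $\epsilon$ are shifts of $V$, then so are all $\sigma'$-stable objects of mass less than $\epsilon/2$. If moreover $V$ is $\sigma$-stable of mass less than $\epsilon/4$, then it is $\sigma'$-stable.
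\end{enumerate}
\end{lemma}

\begin{proof}
Both $\cP(0,1]$ and $\cP'(0,1]$ are tilts of $\cP(-\frac12,\frac12]$. In case (1) each torsion class consists of the objects all of whose non-zero quotients have $\im Z>0$. So the two hearts agree, and similarly $\cP[0,1)=\cP'[0,1)$.

In case (2), the $\sigma$-stable factors of a $\sigma'$-stable object of mass less than $\epsilon/2$ are all equal to a single shift of $V$. There is only one factor because $\Ext^1(V,V)=0$. For the last claim, apply this to the $\sigma'$-stable factors of $V$.
\end{proof}

We call $\sigma$ \emph{geometric} if every $\cO_y$ is stable of phase $1$. The next lemma follows \cite{Br3,BM}.

\begin{lemma}\label{geom}
A geometric stability condition is determined by its central charge. Its only stable objects of class $\delta$ and phase $1$ are the $\cO_y$.
\end{lemma}

\begin{proof}
Let $E\in\cP(0,1]$ be stable and not a skyscraper. By Serre duality $\Hom^k(E,\cO_y)=0$ unless $0\le k\le2$. So $E$ is locally a complex of free modules on the threefold in degrees $[-2,0]$, and $H^{-2}(E)=0$ because it is torsion-free. If $E$ has phase $1$ then $\Hom(E,\cO_y)=0$ as well. In that case $E[-1]$ is a sheaf of homological dimension one, and so has positive rank on $S$.

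Thus $\cP(0,1]$ is the tilt of the category of sheaves at a torsion pair $(\T,\F)$. Let $(\T',\F')$ come from another geometric stability condition with the same $Z$. The signs of $Z$ force $\T\cap\F'=\T'\cap\F=0$, and so $\T=\T'$.
\end{proof}

Let $\B\subset\D$ be a heart of finite length, and let $x\colon\Gamma\to\R$ be linear. Let $\T_x\subset\B$ consist of the objects whose non-zero quotients all have $x>0$, and $\F_x$ of those whose non-zero subobjects all have $x<0$. Let $\cP_x$ consist of the objects with $x=0$ whose subobjects all have $x\le0$. Let $\cH_x=\langle\T_x,\T_x^\perp[1]\rangle$ be the tilt of $\B$ at $\T_x$.

\begin{defn}
A linear map $W\colon\Gamma\to\R$ is admissible for $(\B,x)$ if there are $c,C>0$ such that $W(E)+C|x(E)|\ge c\|E\|$ for all $E$ in $\T_x$, $\cP_x$ or $\F_x$.
\end{defn}

\begin{lemma}\label{king}
The admissible $W$ parametrise a continuous family of stability conditions with central charge $W+ix$, heart $\cH_x$ and $\cP(0)=\cP_x$. Any sufficiently close deformation of one of them has heart $\cH_{x'}$, where $x'$ is the imaginary part of its central charge.
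\end{lemma}

\begin{proof}
If $W$ is positive on the simple objects of $\B$, we take the stability condition with $\cP(-\frac12,\frac12]=\B$. Now move along the segment from such a point to a given admissible $W$. The constants $c,C$ can be chosen uniformly on the segment, and by Lemma \ref{small} the categories $\cP(0)$ and $\cP(0,1)$ do not change. It suffices to bound the support constant.

For phase $0$ the bound is immediate. A semistable $E\in\cP(0,1)$ lies in an exact sequence $0\to F[1]\to E\to T\to0$, with $F\in\F_x$ and $T\in\T_x$. We have $x(E)=x(T)+|x(F)|$, so comparing phases gives $W(T)\le|W(E)|$ and $W(F)\le|W(E)|$. Hence $c\|E\|\le2|W(E)|+Cx(E)$.

For the last claim, deform the whole segment and apply Lemma \ref{small} again.
\end{proof}

Sheaves in $\D$ have Harder--Narasimhan filtrations for the slope $\deg/\rk$, which we take to be $+\infty$ in rank zero. A semistable sheaf $G$ of positive rank is a sheaf on $S$, because the tautological map $G\to G\otimes\omega_S$ lowers the slope and so vanishes. We define the \emph{angle} of a semistable sheaf to be $\frac1\pi\arg(-\deg+i\rk)\in(0,1)$ in positive rank, and $1$ in rank zero. A shift adds $1$ to the angle. If the slope $s\in\R$ has angle $\psi$, we write $\Coh^s$ for the heart of objects whose factors have angles in $(\psi,\psi+1]$. The $\cO_y$ are simple in $\Coh^s$, so a stability condition with this heart and $Z(\delta)=-1$ is geometric.

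We recall some facts from \cite{KO}. An exceptional object on $S$ is a shift of a vector bundle, or of a line bundle on a $(-1)$-curve. Its restriction to a smooth anticanonical curve is simple, and hence stable, so it has a well-defined angle. For an exceptional pair $(F,F')$ the space $\Hom^\bullet_S(F,F')$ is concentrated in a single degree, and restriction to that elliptic curve does not change it. So if the angles are $\phi$ and $\phi'$, then
\begin{equation}\label{degree}
\Hom^k_S(F,F')\ne0\quad\Longrightarrow\quad\phi<\phi'+k<\phi+1 .
\end{equation}
The inequalities are strict because equality would give $\chi(F,F')=0$. The pushforwards of $F$ and $F'$ to $\D$ are spherical. They satisfy $\Hom^\bullet_\D(F,F')=\Hom^\bullet_S(F,F')$, and $\Phi_F(F')$ is the pushforward of the left mutation.

\begin{lemma}\label{slope}
Suppose that the simple objects of $\B$ are pushforwards of exceptional objects. Let $x$ be a positive multiple of $\deg-s\rk$, and let $\psi$ be the angle of $s$.
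\begin{enumerate}
\item If the simple objects have angles in $(\psi-1,\psi+1)$, then $\cH_x=\Coh^s$.
\item If they have angles in $(\psi-1,\psi+1]$, then $\rk\ge-C|x|$ on $\F_x$ for some $C$. Each simple object of $\cP_x$ either has $\rk\ge0$, or is a simple object of $\B$ of angle $\psi+1$.
\item If they have angles in $[\psi-1,\psi+1)$, then $\rk\ge-C|x|$ on $\T_x$ for some $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In cases (1) and (2) we have $\B\subset\langle\Coh^s,\Coh^s[-1]\rangle$. So $\Coh^s$ is the tilt of $\B$ at the torsion pair $\T=\B\cap\Coh^s$, $\F=\B\cap\Coh^s[-1]$. Here $x\ge0$ on $\T$ and $x\le0$ on $\F$.

An object of $\Coh^s$ with $x=0$ is built from skyscrapers and objects of angle $\psi+1$. It has no non-zero map to a simple object of $\B$ of angle less than $\psi+1$. For skyscrapers this holds because such a simple object is $G[k]$ with $G$ a pure sheaf and $k\le1$, and $G$ is a bundle on $S$ if $k=1$. So every non-zero object of $\T$ with $x=0$ has a simple quotient of angle $\psi+1$. In case (1) this shows that $\T=\T_x$. In case (2) a simple object of $\cP_x$ lies in $\T$ or in $\F$. In the first event it equals its simple quotient, and in the second it has $\rk\ge0$.

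For the inequality in (2), fix $s''>s$ so close to $s$ that (1) applies to all $s'\in(s,s'']$. An object $F\in\F_x$ has finitely many classes of subobjects. So by (1) it lies in $\Coh^{s'}[-1]$ when $s'$ is close enough to $s$. As $F\in\B$, it then lies in $\Coh^{s''}[-1]$. This gives $(s''-s)\rk F\ge\deg F-s\rk F$, as required. Part (3) is proved in the same way, with $s''<s$.
\end{proof}

\section{Real periods}

In this section we lift the periods over the whole $u$-plane when $m\in\Tb^\circ$ is real. We use the result to construct stability conditions near $u=\infty$ for every $m$.

The rays which contain cuts divide the plane into sectors. Let $\Sigma$ be one of them, together with the ray bounding it on the anticlockwise side. We identify the lattice over $\Sigma$ with $\Gamma$ by transport from $M_\infty$, and extend this branch to the cut plane. On the boundary ray we take limits from inside $\Sigma$. Since $\rk e>0$ near infinity, on $\Sigma$ we have $e=t(1,s)$ with $t>0$. The slope $s$ is constant on rays and decreases anticlockwise.

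Join a distant point of $\Sigma$ to the critical values $p_1,\dots,p_n$ by paths which run in towards $o$ and then out along the rays. This gives a distinguished basis $\gamma_1,\dots,\gamma_n$, which we orient so that the cut from $p_i$ has direction $-\gamma_i$. We choose a corresponding full exceptional collection, and write $V_1,\dots,V_n$ for its pushforward to $\D$. As $e$ reverses orientation, after even shifts the angles satisfy
\[
\psi+1\ge\phi_1\ge\dots\ge\phi_n>\psi-1
\]
for the angle $\psi$ of every ray in $\Sigma$. Equality on the left holds only for the boundary ray. By \eqref{degree} and Serre duality, $\Hom^\bullet(V_i,V_j)$ lies in degrees $1$ and $2$ for $i\ne j$. The $V_i$ generate $\D$, so they are the simple objects of a heart $\A$ of finite length \cite{KY}.

\begin{rmk}
Hearts of this kind were studied in \cite{BSt}, and related to the mirror surface in \cite{Bou}. For these hearts, Lemma \ref{slope}(2) is close to the attractor conjecture of \cite{BMP}.
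\end{rmk}

The central charge $W_0=Z_o$ is real. By \eqref{riemann}, the function $(Z-W_0)(\xi)$ is real and strictly increasing outwards along the ray of direction $\xi$. Since $Z(\gamma_i)$ vanishes at $p_i$, we find that $W_0(\gamma_i)\ge0$, with equality only if $p_i=o$.

Let $u\in\Sigma$ be a regular value, $u\neq o$, with angle $\psi$. Let $J=\{j\mid\phi_j=\psi+1\}$, which is empty unless $u$ lies on the boundary ray. Write $J=J'\sqcup J''$, where $j\in J''$ if $p_j$ lies further out than $u$. The $V_j$ for $j\in J$ are mutually orthogonal, and for $I\subset J$ we write $\Phi_I$ for the product of the corresponding twists. Let $\B$ be the tilt of $\A$ in which $V_j$ is replaced by $V_j[-1]$ for each $j\in J'$.

\begin{prop}\label{adm}
Write $Z_u=W+ix$. Then $W$ is admissible for $(\B,x)$. Let $\sigma_{u'}$, for $u'$ near $u$, be the resulting stability conditions with central charge $Z_{u'}$. Then $\sigma_{u'}$ has a heart of the form $\Coh^{s'}$ on the clockwise side of the ray through $u$, and $\Phi_{J''}\sigma_{u'}$ has such a heart on the anticlockwise side.
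\end{prop}

\begin{proof}
Let $j\in J$ and $k\notin J$. By \eqref{degree}, $\Hom^\bullet(V_j,V_k)$ lies in degree $1$ if $\phi_k>\psi$, and in degree $2$ otherwise. The simple objects of the tilt are universal extensions, so we obtain the following lists of simple objects.
\[
\begin{array}{c|cccc}
 & k\in J' & k\in J'' & \psi<\phi_k<\psi+1 & \phi_k\le\psi\\ \hline
\B & V_k[-1] & V_k & \Phi_{J'}V_k & V_k\\
\Phi_{J''}\B & V_k[-1] & V_k[-2] & \Phi_JV_k & \Phi_{J''}V_k
\end{array}
\]
All of these are pushforwards of exceptional objects. Those in the third column are extensions of $V_k$ and copies of the $V_j$, and have $x>0$, so their angles lie in $(\psi,\psi+1)$. Those in the last column are extensions of $V_k$ and copies of the $V_j[-1]$, so their angles lie in $(\psi-1,\psi]$.

Thus Lemma \ref{slope}(2) applies to $\B$, and Lemma \ref{slope}(3) applies to $\Phi_{J''}\B$. The twist $\Phi_{J''}$ preserves $x$ and changes $\rk$ by a multiple of $x$. Therefore $\rk\ge-C|x|$ on both $\F_x$ and $\T_x$.

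Consider the closed cone
\[
\mathcal C=\Big\{\gamma\in\sum_i\R_{\ge0}\gamma_i\ \Big|\ \rk\gamma\ge-C|x(\gamma)|\Big\}.
\]
As $W-W_0$ factors through $N$, we have $W=W_0+\alpha\rk+\beta x$, where $\alpha=(W-W_0)(1,s)>0$. If $\gamma\in\mathcal C$ is non-zero and $x(\gamma)=0$, then $W_0(\gamma)$ and $\rk\gamma$ are non-negative. They are not both zero, since $W_0$ vanishes on at most one $\gamma_i$ and no $\gamma_i$ lies in $\Gamma_0$. So $W(\gamma)>0$, and by compactness $W+C'|x|\ge c\|-\|$ on $\mathcal C$ for suitable $c,C'>0$. Moreover $W$ is positive on $V_j$ for $j\in J''$, and on $V_j[-1]$ for $j\in J'$.

Every object of $\B$ has a subobject lying in $\A$ whose quotient is a sum of objects $V_j[-1]$ with $j\in J'$. For an object of $\T_x$ this quotient is zero, so its class lies in $\mathcal C$. For an object of $\F_x$ the subobject has class in $\mathcal C$. A simple object of $\cP_x$ is $V_j[-1]$ with $j\in J'$, or is $V_j$ with $j\in J''$, or has class in $\mathcal C$. This proves admissibility.

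The remaining claims follow from Lemma \ref{king} and Lemma \ref{slope}(1). We apply these to $\B$ for slopes slightly greater than $s$, and to $\Phi_{J''}\B$ for slopes slightly less than $s$.
\end{proof}

\begin{prop}\label{real}
For real $m\in\Tb^\circ$ the $\sigma_u$ extend to a lift of the periods over the universal cover of $M_m$. An anticlockwise loop around $p_j$ acts by a spherical twist, which is $\Phi_{V_j}$ for a suitable choice of $\Sigma$.
\end{prop}

\begin{proof}
By \eqref{node}, the central charge of $\Phi_{J''}\sigma_{u'}$ is the continuation of $Z$ into the next sector along a path passing outside all the critical values. So by Lemma \ref{geom} the local families of Proposition \ref{adm}, taken for all sectors, agree on overlaps up to twists and tensor products with line bundles. Hence the periods lift along every path which avoids $o$. Suppose that $p_j\ne o$ lies on the boundary ray of $\Sigma$. Comparing the crossings just outside and just inside $p_j$ shows that the loop around it acts by $\Phi_{V_j}$.

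If $o$ is a regular value, then $\re Z$ is positive on all the $\gamma_i$ near $o$. The stability conditions with $\cP(-\frac12,\frac12]=\A$ then extend the lift over $o$. If $o=p_j$, choose $\Sigma$ to contain the ray opposite to its cut. The same description holds on the half-disc $\re Z(\gamma_j)>0$. On leaving this half-disc in either direction, $\A$ is replaced by one of its two simple tilts at $V_j$, while the central charges of the other simple objects stay close to the positive numbers $W_0(\gamma_k)$. These two tilts differ by $\Phi_{V_j}$ \cite[Sect 7]{BSm}.
\end{proof}

\begin{prop}\label{volume}
If $R$ is large enough, the periods on $\widetilde M_\infty$ are the central charges of a continuous family of geometric stability conditions, on which $\pi_1(M_\infty)$ acts by line bundles. Stable objects whose class is not in $\Z\delta$ have mass at least $c\log|u|$, where $c>0$ is locally uniform in $m$.
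\end{prop}

\begin{proof}
Fix a real parameter in $\Tb^\circ$, and a ray of rational slope $s$ in the interior of a sector. Put $x=\deg-s\rk$. The proof of Proposition \ref{adm} shows that $W_0+\alpha\rk+\beta x$ is admissible for all $\alpha>0$ and $\beta\in\R$. Since $W_0(\delta)=-1$, there is a class $b\in H^2(S,\R)$ with $H\cdot b=s$ such that
\[
Z_\alpha=-\ch_2^b+\alpha\rk+ix,\qquad \ch^b=e^{-b}\ch,
\]
defines a stability condition with heart $\Coh^s$ for all large $\alpha$.

We claim that the semistable objects satisfy
\[
Q=(\ch^b_1)^2-2\rk\ch_2^b+x^2\ge0 .
\]
The argument is the usual one for surfaces \cite[Sect 6]{MS}. For slope-semistable sheaves of positive rank the claim follows from Bogomolov's inequality. For sheaves of rank zero it holds because every irreducible curve on $S$ has self-intersection at least $-1$ and degree at least $1$. The form $Q$ is negative semi-definite on $\ker Z_\alpha$, so the condition $Q\ge0$ is preserved by adding classes of equal phase.

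It is thus enough to treat a stable $E\in\Coh^s$. We use induction on $x(E)$, which takes discrete values. If $x(E)=0$ then $E$ is a skyscraper or a shifted semistable sheaf. Suppose that $x(E)>0$, and increase $\alpha$. If $E$ becomes strictly semistable, its factors have smaller $x$ and we are done. Otherwise every non-zero subobject $E'$ satisfies $x(E')>0$ and $\rk E'/x(E')\ge\rk E/x(E)$. Apply this to the filtration of $E$ by angles. We find that $E$ is a semistable sheaf, possibly of rank zero, or else that $H^{-1}(E)$ is semistable and $H^0(E)$ has finite length. In each case $Q(E)\ge0$, which proves the claim.

Now put $\alpha=dt^2/2$ and multiply the imaginary part by $t$. This gives a stability condition $\sigma^t$ with central charge $Z^t=-\int e^{-b-itH}\ch$. Let $c^\perp$ be the component of $\ch_1^b$ in the negative definite space $H^\perp$. For semistable objects the claim gives
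\[
-(c^\perp)^2+2\alpha\rk^2\le2x^2+2\rk\re Z^t\le2x^2+\alpha\rk^2+(\re Z^t)^2/\alpha ,
\]
and therefore
\begin{equation}\label{bog}
\|c_1\|+t|\rk|\le C|Z^t|/t .
\end{equation}

Let $t=\frac1{2\pi}\log|u|$, and keep $\log m$ and $\arg u$ bounded. By \eqref{large} we have $Z-Z^t=O(\|c_1\|+t|\rk|)$. So for large $t$ the period $Z$ is the central charge of a small deformation of $\sigma^t$, and the bound on masses follows from \eqref{bog}. The stable factors of $\cO_y$ have mass at most $2$ and phase close to $1$. Their classes are thus positive multiples of $\delta$, so $\cO_y$ is stable. Lemmas \ref{infinity} and \ref{geom} now extend the family equivariantly to $\widetilde M_\infty$.
\end{proof}

We call this the \emph{large volume family}, and let $\Stab^0(\D)$ be the component containing it. By Lemma \ref{geom} it agrees with the lifts of Proposition \ref{real}.

\section{Attractor flows}

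In this section we prove estimates which hold whenever the periods lift over a $u$-plane. They depend only on the periods, and this is what will allow us to vary $m$.

\begin{defn}\label{good}
We call $m\in\Tb^\circ$ good if the large volume family over $m$ extends to a lift of the periods over the universal cover of $M_m$, and if for each path to a critical value $p$ there is a spherical object $V$, whose class is the thimble, such that
\begin{enumerate}
\item the anticlockwise loop around $p$ acts by $\Phi_V$;
\item for some $\epsilon>0$, the stable objects of mass less than $\epsilon$ at points close to $p$ are exactly the shifts of $V$.
\end{enumerate}
We call the shifts of $V$ vanishing objects.
\end{defn}

It is enough to check these conditions on one distinguished system of paths, as the others then follow by equivariance.

Let $E$ be stable at $u$, with phase $\theta$ and class $\gamma\notin\Gamma_0$. The \emph{attractor flow} moves $u$ with velocity $-e^{i\pi\theta}\overline{\omega_u(\gamma)}$. Along it the phase of $E$ is constant, and its mass decreases at the rate $|\omega_u(\gamma)|$ per unit length. By \eqref{riemann}, for any class $\gamma'$ we have
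\begin{equation}\label{monotone}
\frac{d}{dt}\im\big(e^{-i\pi\theta}Z(\gamma')\big)=-A_u\langle\gamma,\gamma'\rangle .
\end{equation}
At the first point where $E$ fails to be stable, we say that it \emph{decays} into its Jordan--H\"older factors. Following the flow of each factor in turn produces the \emph{flow tree} of $E$, whose edges we label by their classes.

\begin{lemma}\label{harnack}
Suppose that the periods lift over a closed disc $U\subset M_m$, and let $\nu$ be a norm on $N$ with $\nu\le|\omega_u|$ for all $u\in U$. Then every object $E$ which is semistable at $u\in U$ satisfies
\[
|Z_u(E)|\ge\operatorname{dist}(u,\partial U)\,\nu(E).
\]
\end{lemma}

\begin{proof}
Suppose that a stable object violates the inequality. Its class is not in $\Gamma_0$, so we can follow its flow. The left side decreases at least as fast as the right, so the violation persists. The flow cannot reach $\partial U$, where the right side is zero. It cannot continue indefinitely, as the mass stays positive. So the object decays, and by the triangle inequality one of its factors is again a violator. Masses are bounded below on $U$ by compactness, so each decay loses a definite amount of mass. Repeating the argument gives a contradiction.
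\end{proof}

\begin{cor}\label{uniform}
Let $m_0\in\Tb$ be arbitrary, and take a path in $M_{m_0}$ starting in $M_\infty$. Then one support constant serves, on a neighbourhood of the path, for all good $m$ close to $m_0$.
\end{cor}

\begin{proof}
This is true at the start of the path by Proposition \ref{volume}. The difference $Z_{u'}-Z_u$ factors through $N$. So by Lemma \ref{harnack} the path divides into a number of small deformations which is independent of $m$.
\end{proof}

\begin{prop}\label{realgood}
Every real $m\in\Tb^\circ$ is good.
\end{prop}

\begin{proof}
By Proposition \ref{real} only condition (2) remains. If $p_j=o$, it is clear from the description of the hearts near $o$ in the proof of that proposition.

Otherwise let $u$ approach $p_j$ from inside, along the boundary ray of a sector. The slope $s$ is that of $\gamma_j$, so it is rational, and the non-zero values of $\im Z_u$ stay away from zero. A stable object of small mass is therefore a shift of a simple object of $\cP_x$. These were listed in the proof of Proposition \ref{adm}. They include $V_j$, and $W$ stays bounded below on all the others. So (2) holds along the ray.

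By \eqref{node}, the norms $|\omega_{u'}|$ on the disc $|u'-u|\le\frac12|u-p_j|$ are comparable to $|\omega_u|$, uniformly as $u\to p_j$. By Lemma \ref{harnack}, one turn around any small circle centred at $p_j$ is then a composite of a bounded number of small deformations. Lemma \ref{small}(2) and equivariance give (2) in all directions.
\end{proof}

We call a phase \emph{generic} if no non-zero element of $Z(\Gamma_0)$, or of $Z_p(\Gamma)$ for a critical value $p$, has that phase. For a given $m$ this excludes countably many phases.

\begin{prop}\label{trees}
The conclusions of Theorem \ref{flow} hold for good $m$ and generic phases.
\end{prop}

\begin{proof}
By equivariance and Proposition \ref{volume}, masses are bounded below away from the critical values. So for small $\epsilon$ every stable object of mass less than $\epsilon$ is a vanishing object close to its critical value. It flows to that value without decaying.

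Since the phase $\theta$ is generic, no factor in a decay has class in $\Gamma_0$. By \eqref{systole} every branch of the tree is bounded and has finite length. So an edge which does not end in a decay tends to a critical value $p$. Along any flow line tending to $p$, the function $\im(e^{-i\pi\theta}a)$ is monotone by \eqref{monotone}. Hence $\arg a$ is bounded, and $Z(\gamma)$ tends to $Z_p(\gamma)$. This limit is zero because $\theta$ is generic. Such an edge therefore carries a vanishing object.

In every decay of a class $\gamma$, some factor $\gamma'$ has $\langle\gamma,\gamma'\rangle\ne0$. For otherwise, by \eqref{monotone}, the factors would be stable of equal phase just before the decay. By \eqref{monotone} again, such a $\gamma'$ has phase $\theta$ at no more than one point of the flow line of $\gamma$. The part of this line on which the mass is at least $\epsilon$ is compact, so the support property allows only finitely many classes of factors along it. Thus each labelled edge can end in only finitely many ways.

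By K\"onig's lemma it remains to exclude an infinite chain of edges, each labelled by a factor in a decay of the previous one. The masses along such a chain decrease and are at least $\epsilon$, so the mass shed at the $k$th decay tends to zero. Hence the chain converges to a critical value, and eventually sheds only copies of the vanishing object, of class $\pm v$. From then on $\langle\gamma,v\rangle$ is constant along the chain, and it is non-zero by the previous paragraph. So $\im(e^{-i\pi\theta}a)$ is strictly monotone. But it vanishes at every decay, which is a contradiction.
\end{proof}

\begin{cor}\label{maximum}
Let $m$ be good, and let $U$ be a closed disc containing a single critical value $p$ in its interior and no other. Let $v$ be the thimble, and let $\|-\|_v$ be a norm on $(\Gamma/\Z v)\otimes\R$. If stable objects satisfy $\|E\|_v\le C|Z(E)|$ on $\partial U$, then they do so on all of $U\setminus\{p\}$, with the same $C$.
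\end{cor}

\begin{proof}
The monodromy around $p$ preserves $\|-\|_v$. Suppose first that $[E]\notin\Gamma_0$. After a small move of $u$ we may assume that the phase is generic. Stop each branch of the flow tree when it meets $\partial U$. Modulo $v$, the class of $E$ is the sum of the classes of the objects reaching $\partial U$, and their total mass is at most that of $E$. This gives the inequality.

If $[E]\in\Gamma_0$, then $Z(E)$ is constant, and we move along any path towards $\partial U$. Either $E$ remains stable and we are done, or it decays and it suffices to treat the factors. Those with class outside $\Gamma_0$ have been dealt with. If a factor has class in $\Gamma_0$, then so does the sum of the others, so they are not all copies of the vanishing object. The mass of this factor is then at most $|Z(E)|-\epsilon$, and we conclude by induction.
\end{proof}

\section{Stability conditions}

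In this section we prove Theorems \ref{main} and \ref{flow}. We show that the good parameters form an open and closed subset of $\Tb^\circ$. We then extend the lift over the parameters at which singular fibres collide.

\begin{prop}\label{allgood}
Every $m\in\Tb^\circ$ is good.
\end{prop}

\begin{proof}
The set $\Tb^\circ$ is connected, and it contains real points because these are Zariski dense in $\Tb$. By Proposition \ref{realgood} it suffices to find, around each $m_0\in\Tb^\circ$, a ball $O$ all of whose points are good as soon as one of them is.

For $m$ near $m_0$, divide the $u$-plane into a neighbourhood $\{|u|\ge R_0\}$ of infinity, small discs $U_i=\{|a_i|\le r\}$ in the coordinates of \eqref{node}, and the remaining compact core. By Corollary \ref{uniform}, one support constant serves on a fundamental domain over a neighbourhood of the core, for all good $m$ near $m_0$. By Corollary \ref{maximum}, stable objects over $U_i$ then satisfy $\|E\|_{v_i}\le C|Z(E)|$, with $C$ independent of $m$.

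Let $m\in O$ be good and let $m'\in O$. Over the core we compare the periods at equal values of $u$. If $O$ is small enough, then $Z_{m',u}$ gives a small deformation of the stability condition at $(m,u)$. This holds on the fundamental domain, and hence on all branches by equivariance. Over $U_i$ we compare the periods at equal values of $\log a_i$. By \eqref{node} their difference is $h_{m',a_i}-h_{m,a_i}$. This vanishes on $v_i$, so it is bounded by $C'|m-m'|\,\|-\|_{v_i}$. We again obtain a small deformation if $O$ is small enough. The required size of $O$ does not depend on $m$.

These deformations and the large volume family are continuous in $m'$, and they agree along the boundary circles when $m'=m$. So they glue to a lift for each $m'\in O$. Condition (1) of Definition \ref{good} persists by uniqueness of lifts, and condition (2) by Lemma \ref{small}(2).
\end{proof}

The proof shows that condition (2) holds locally uniformly in $m$.

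\begin{proof}[Proof of Theorems \ref{main} and \ref{flow}]
Let $(m_0,u_0)\in M$ be arbitrary. Choose a branch of the large volume family, and a path in $M_{m_0}$ from $M_\infty$ to $u_0$. By Corollary \ref{uniform} and Proposition \ref{allgood}, there is a ball $O$ around $m_0$ with the following property. For any $m\in O\cap\Tb^\circ$, the periods of all $m'\in O$ give small deformations of the lift for $m$ on a neighbourhood of the path. Fixing one such $m$, we obtain a continuous lift over the product of $O$ with this neighbourhood. It agrees with the large volume family at the start of the path. Hence it agrees with the lift of Proposition \ref{allgood} for every $m'\in O\cap\Tb^\circ$.

We have now covered $M$ by open sets carrying lifts of the periods. On each component of an overlap, two such lifts differ by a composite of spherical twists and tensor products with line bundles, since this can be checked at a point over $\Tb^\circ$. So the lifts can be continued along every path, and they define $f\colon\widetilde M\to\Stab^0(\D)$. This map is holomorphic because its central charge is.

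For $g\in\pi_1(M)$, the maps $f\circ g$ and $f$ differ by an autoequivalence which acts on $\Gamma$ by the monodromy. This holds near one point, and therefore everywhere. The image $\rho(g)$ of the autoequivalence in $\Aut^0(\D)$ is uniquely determined, so $\rho$ is a homomorphism. Its values on the stated loops are given by Definition \ref{good} and Proposition \ref{volume}.

Theorem \ref{flow} follows from Propositions \ref{trees} and \ref{allgood}.
\end{proof}

\section{Autoequivalences}

In this section we prove Theorem \ref{inj}. We first determine which monodromy transformations can preserve geometric stability. This gives injectivity near infinity and for real $m$. We then show that any self-intersection of $f$ would persist to a real value of $m$.

Let $G=\rho(\pi_1(M))$ and $G_\infty=\rho(\pi_1(M_\infty))$. Let $\Sph(\D)\subset G$ be the image of $\pi_1(M_m)$ for $m\in\Tb^\circ$, which is generated by the twists in vanishing objects. Over $\Tb^\circ$ the space $M$ is a fibre bundle with a section in $M_\infty$, so $G=\Sph(\D)\cdot G_\infty$.

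\begin{lemma}\label{standard}
If $g\in G$ takes some geometric stability condition to a geometric one, then $g\in G_\infty$.
\end{lemma}

\begin{proof}
We may assume that $g\in\Sph(\D)$, so that $g$ acts trivially on $\Gamma_0$. By Lemma \ref{geom} it permutes the skyscrapers, so it preserves the category of sheaves. It therefore preserves the half-plane $\rk\ge0$ in $N$. Hence it preserves the rank, and the degree of classes of rank zero. On $\Pic S=\{\rk=0\}/\Z\delta$ it is unipotent, being trivial on $H^\perp$. It permutes the finitely many effective classes of each degree, so it is trivial on $\Pic S$.

The line bundles on $S$ are the sheaves of rank one which have no non-zero subsheaf of rank zero, and on which every $\Ext^1(\cO_y,-)$ vanishes. So $g$ permutes them. As they span $\Gamma$, it acts on $\Gamma$ as the tensor product with $L=g(\cO_S)$. By Lemma \ref{geom}, $g=-\otimes L$ in $\Aut^0(\D)$.

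Triviality on $\Gamma_0$ means that $c_1(L)$ is a rational multiple of $H$. Let $k$ be the divisibility of $H$. Then $k$ divides $\langle-,-\rangle$, so $\Sph(\D)$ acts trivially on $\Gamma/k\Gamma$, and $k$ divides $c_1(L)$. Thus $L$ is a power of $\omega_S$, and $g\in G_\infty$.
\end{proof}

Write $\widehat M=\widetilde M/\ker\rho$, and let $\widehat M_\infty\subset\widehat M$ be the image of $\widetilde M_\infty$. The map $f$ is an immersion because $Z$ is. So
\[
\cR=\{(z,z')\in\widehat M\times\widehat M\mid z\ne z',\ f(z)=f(z')\}
\]
is a closed analytic set, and we must show that it is empty. The two points of a pair in $\cR$ have the same $m$, by Lemma \ref{infinity}. We write $u$ and $u'$ for their other coordinates.

\begin{lemma}\label{nopairs}
No pair in $\cR$ has both points over $M_\infty$, and no pair lies over a real $m\in\Tb^\circ$.
\end{lemma}

\begin{proof}
If both points lie over $M_\infty$, translate so that $z\in\widehat M_\infty$. Lemma \ref{standard} shows that $z'\in\widehat M_\infty$ too. But $Z$ is injective there.

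Now let $m\in\Tb^\circ$ be real. Let $\widehat\Sigma\subset\widehat M$ be the union of those lifts of open sectors whose ends lie in $\widehat M_\infty$. It is preserved by $G_\infty$, and on it the hearts have the form $\Coh^s$. A point of $\widehat\Sigma$ is determined by $Z|_{\Gamma_0}$ and $\im Z$, because $s$ is strictly monotone as we go around $o$.

Suppose that $f(z)=f(z')$. Since $e$ is a local homeomorphism, there are points $z_1,z_1'$ over $m$, arbitrarily close to $z,z'$, which have equal $\im Z$ and lie over open sectors. Translate so that $z_1\in\widehat\Sigma$. By Lemma \ref{small}(1) the hearts at $z_1$ and $z_1'$ agree, so $f(z_1')$ is geometric. Lemma \ref{standard} gives $z_1'\in\widehat\Sigma$, and so $z_1=z_1'$. Hence $z=z'$.
\end{proof}

\begin{lemma}\label{open}
The projection $\cR\to\Tb$ is locally finite and open.
\end{lemma}

\begin{proof}
Locally $\cR$ is defined by $Z_{m,u}=Z_{m,u'}$, for two branches of $Z$ which agree on $\Gamma_0$. These are two equations in $(u,u')$, so it suffices to show that their solutions are isolated for fixed $m$.

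If they are not, then $f(u)=f(u')$ for a local biholomorphism $u\mapsto u'$. The fibres over $u$ and $u'$ have proportional periods, so they have the same $j$-invariant. As $j$ is a non-constant rational function, $u'$ is an algebraic function of $u$. Continue it along a general path on which $u\to\infty$. We obtain a path in $\cR$ along which $Z$ is unbounded, by \eqref{large}. As $\Omega$ is holomorphic away from $D$, the periods stay bounded along an algebraic arc with a finite endpoint. So $u'\to\infty$ as well, contradicting Lemma \ref{nopairs}.
\end{proof}

\begin{lemma}\label{proper}
Let $(z_k,z_k')\in\cR$ lie over $m_k\to m\in\Tb^\circ$. Then $u_k$ is bounded. If $\Delta(m_k,u_k)$ is bounded away from zero, then after translating by elements of $G$ a subsequence converges in $\cR$.
\end{lemma}

\begin{proof}
The least mass of a stable object tends to zero exactly when $u$ approaches a critical value. The least mass of a stable object with class outside $\Gamma_0$ tends to infinity exactly when $u\to\infty$. Both statements hold locally uniformly on $\Tb^\circ$, by Proposition \ref{volume} and the proof of Proposition \ref{allgood}. So if $u_k$ or $u_k'$ tended to infinity along a subsequence then both would, contradicting Lemma \ref{nopairs}. Likewise, if $u_k$ stays away from the critical values then so does $u_k'$.

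We may then assume that $z_k\to z$, and that $z_k'=g_ky_k$ with $g_k\in G$ and $y_k\to y$. For a fixed object $E$, the mass of $g_kE$ at $z_k$ equals the mass of $E$ at $y_k$, which is bounded. By the support property we can pass to a subsequence on which all the $g_k$ act in the same way on $\Gamma$. Autoequivalences preserve the metric on $\Stab(\D)$ \cite[Sect 8]{B}, so $g_kf(y)\to f(z)$. The terms of this sequence have equal central charges, so it is eventually constant. Hence $g_k$ is eventually constant in $\Aut^0(\D)$, and the pairs converge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inj}]
For $m\in\Tb^\circ$ let $\varphi(m)$ be the supremum of $\log|\Delta(m,u)|$ over all pairs in $\cR$ lying over $m$. We put $\varphi(m)=-\infty$ if there are none. By Lemma \ref{proper}, $\varphi$ is upper semicontinuous with values in $[-\infty,\infty)$, and the supremum is attained when it is finite.

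Suppose that it is attained over $m$ at a point of $\cR$. By Lemma \ref{open}, a neighbourhood of this point is a finite branched cover of a neighbourhood of $m$. The maximum of $\log|\Delta|$ over the sheets is a plurisubharmonic function, which is at most $\varphi$ and equals $\varphi$ at $m$. So $\varphi$ satisfies the sub-mean value inequality at $m$. Thus $\varphi$ is plurisubharmonic on $\Tb^\circ$, or identically $-\infty$.

By Lemma \ref{nopairs}, $\varphi=-\infty$ at all real points. These form a totally real submanifold of maximal dimension, which is not pluripolar. Hence $\varphi$ is identically $-\infty$, and $\cR$ has no points over $\Tb^\circ$. As $\Tb^\circ$ is dense and the projection $\cR\to\Tb$ is open, $\cR$ is empty.
\end{proof}

\end{document}
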